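# The classification of cubic minimal cones

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify, in every dimension, the irreducible real cubic forms whose zero set is a minimal cone. Apart from cylinders, they are the Clifford cubics and fifteen exceptional cubics. All are harmonic, and the only nonsingular ones are Cartan's four. In particular, this solves Hsiang's 1967 problem on radial cubics.

## 1. Introduction

Let $f$ be an irreducible real cubic form on a Euclidean space $V$ of dimension $N$. Its regular real zeros are Zariski dense in its complex zero set. So the cone $f^{-1}(0)$ is minimal at its regular points exactly when $f$ divides
$$\mathcal Lf=|\nabla f|^2\Delta f-\sum f_if_jf_{ij}.$$
We then call $f$ *minimal*. We call it *radial* if $\mathcal Lf=\lambda|x|^2f$, and *essential* if its cone is not a cylinder. Forms are *congruent* if they agree up to an isometry and a nonzero factor.

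Hsiang [H] classified quadratic minimal cones, began the study of cubic ones, and asked for all radial cubics. The best previous results I know are these.

- **Radial cubics.** Peng–Xiao (see [C]) and Tkachev [T1], [NTV, Ch. 6] developed their structure theory. By [T1], an irreducible radial cubic is harmonic, and is either a Clifford cubic or has one of eighteen exceptional types. Twelve types are realized there. The types $(2,5)$, $(5,8)$, $(9,8)$, $(3,14)$, $(3,26)$, $(7,26)$ were left open, and [T3] still reports undecided types in October 2026.
- **Harmonic cubics.** Cui [C] proved that essential harmonic nonradial examples require $N\in\{8,14,26\}$, and constructed one in each of these dimensions.
- **General cubics.** For $N=4$ the only example is Lawson's $\operatorname{Re}(z^2w)$ [P], [W]. Tkachev [T1, §1.4] asked whether irreducible nonharmonic examples exist.

Let $\mathbb F\in\{\mathbb R,\mathbb C,\mathbb H,\mathbb O\}$ have dimension $d$. Let $J=\mathrm{Herm}_3(\mathbb F)$, with $|x|^2=\sum|x_{ij}|^2$, and let $J_0$ be its traceless part.

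**Theorem.** *Up to congruence, the essential irreducible minimal cubics are the following.*

| | cubic | space | $N$ |
|---|---|---|---|
| 1 | $\sum_{i=0}^q z_i\langle A_iy,y\rangle$, with $(A_i)$ a symmetric Clifford system and $q\ge1$ | $\mathbb R^{q+1}\oplus\mathbb R^{2m}$ | $2m+q+1$ |
| 2 | $\det\eta$ (Cartan) | $J_0$ | $5,8,14,26$ |
| 3 | $\det x+\frac12\langle xm,m\rangle$ | $J\oplus\mathbb F^3$, $\mathbb F\neq\mathbb O$ | $9,15,27$ |
| 4 | $\operatorname{Re}\det z$ | $J\otimes\mathbb C$ | $12,18,30,54$ |
| 5 | $\operatorname{Re}\,u(vw)$ | $(\operatorname{Im}\mathbb O)^3$ | $21$ |
| 6 | $\det\eta+\frac16\langle\eta m,m\rangle$ | $J_0\oplus\mathbb F^3$, $\mathbb F\neq\mathbb O$ | $8,14,26$ |

Rows 1–5 are the known radial examples [T1], [T2]. In row 6 the Cayley–Hamilton identity gives $\mathcal Lf=-(|\eta|^2+\frac7{27}|m|^2)f$, so by the theorem these are Cui's examples.

What is new is that the list is complete. Section 3 proves that **every irreducible minimal cubic is harmonic**. Section 5 **excludes the six open types** and proves uniqueness for the others. Section 4 identifies the harmonic nonradial cubics. It overlaps with [C], and I claim no priority for it.

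All cubics outside row 2 have nonzero real critical points. In row 6 take $\eta=\operatorname{diag}(0,1,-1)$ and $m=(\sqrt6,0,0)$. This settles in degree three the question of Perdomo, stated as a conjecture in [C, §1.1], whether nonsingular algebraic minimal hypersurfaces of spheres are isoparametric.

**Corollary.** *An irreducible minimal cubic with no nonzero real critical point is a Cartan cubic.*

## 2. Identities

### 2.1. The algebra of a cubic

Following [NTV], define a commutative product by $\langle xy,z\rangle=T(x,y,z)=D^3f(x,y,z)$. Put $T(x)=6f(x)$, $L_xy=xy$ and $x^3=xx^2$. Define $h\in V$ by $h(x)=\operatorname{tr}L_x=\Delta f(x)$.

We identify vectors with linear forms, and symmetric operators with bilinear and quadratic forms. Everything is extended complex-bilinearly to $V_{\mathbb C}$. Thus $|x|^2=\langle x,x\rangle$, while $\|x\|^2=\langle x,\bar x\rangle$. Braces denote anticommutators, $u\odot v$ is the quadratic form $u(z)v(z)$, and $H(\lambda_1,\lambda_2,\lambda_3)=\sum_{i\le j}\lambda_i\lambda_j$.

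Minimality means that, for some quadratic form $B$,
$$\langle x^2,x^3\rangle=h(x)|x^2|^2+B(x)T(x).\tag{F0}$$
Replace $x$ by $x+z$. The terms of degrees 1, 2, 3 in $z$ give
$$x^2x^2+4xx^3=|x^2|^2h+4h(x)x^3+2T(x)Bx+3B(x)x^2,\tag{F1}$$
$$\begin{aligned}4L_x^3+2\{L_x,L_{x^2}\}+2L_{x^3}={}&h(x)(4L_x^2+2L_{x^2})+3B(x)L_x+T(x)B\\&+4h\odot x^3+6Bx\odot x^2,\end{aligned}\tag{F2}$$
$$\begin{aligned}&4T(z,xz,xz)+\langle4x(xz)+2x^2z-4h(x)xz-B(x)z,\;z^2\rangle\\&\quad=h(z)\big(4|xz|^2+2\langle x^2,z^2\rangle\big)+6B(x,z)\langle x,z^2\rangle+3B(z)\langle x^2,z\rangle.\end{aligned}\tag{F3}$$

Let $Z=\{e\in V_{\mathbb C}:e^2=0\}$ be the complex singular set. For $e\in Z$, (F2) gives
$$L_e(L_e-a)(L_e-b)=0,\qquad a+b=h(e),\quad ab=-\tfrac34B(e).\tag{2.1}$$
For eigenvectors $L_ez_i=\lambda_iz_i$, (F3) gives
$$\omega(\lambda_1,\lambda_2,\lambda_3)\,T(z_1,z_2,z_3)=\sum_{\rm cyc}\big(\lambda_2^2h(z_1)+\tfrac32\lambda_2B(e,z_1)\big)\langle z_2,z_3\rangle,\tag{2.2}$$
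where $\omega=H-(a+b)\sum\lambda_i+ab$. In particular,
$$\omega(a,a,a)=a(3a-2b),\quad\omega(a,a,b)=a^2,\quad\omega(a,a,0)=a(a-b),\quad\omega(0,0,0)=ab.$$

### 2.2. Critical lines and planes

Call a real line or plane $\Pi$ *critical* if there are a unit vector $n\perp\Pi$, an invertible symmetric operator $P$ on $\Pi$, and $\alpha\in\Pi$ such that
$$x^2=P(x)n,\qquad xn=Px+\alpha(x)n\qquad(x\in\Pi).$$
Call it *round* if $P$ is scalar. In that case we rescale $f$ so that $P=1$.

Let $W=(\Pi+\mathbb Rn)^\perp$, $t=\langle n,\cdot\rangle$ and $A_x=L_x|_W$. Let $C$, $\psi$ and $\circ$ be the compressions of $L_n$, $T$ and the product to $n^\perp$. Write
$$n^2=3\varepsilon n+\alpha+\delta\quad(\delta\in W),\qquad\tau=\operatorname{tr}C,\qquad h_n=h(n)=3\varepsilon+\tau.$$
On $n^\perp$ define
$$G=3B-4C^2+\tau C-2\psi(\alpha+\delta,\cdot,\cdot).$$
For $x\in\Pi$, $A=A_x$, $q=P(x)$, $w\in W$ and $y\in n^\perp$, we have
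$$h=h_nn+\alpha+\delta,\qquad3B(x)=4|Px|^2-\tau q,\tag{C1}$$
$$\begin{gathered}B(n,x)=\alpha(Px)-\tfrac\tau2\alpha(x),\qquad B(x,w)=\tfrac23\delta(Aw),\\ qB(n,w)=q\,\delta\big((C-\tfrac\tau2)w\big)+\tfrac23\delta(A^2w),\end{gathered}\tag{C2}$$
$$4A^3-4\alpha(x)A^2-4|Px|^2A+q\big(\tau A+2A_{Px}+2\{A,C\}\big)=0,\tag{C3}$$
$$qG|_W=4\big(ACA+\{A^2,C\}+\{A,A_{Px}\}-h_nA^2\big)-6B(n,x)A,\tag{C4}$$
$$\begin{aligned}4\psi(w,Aw,Aw)&+\psi\big((4A^2-4\alpha(x)A+2qC-B(x))w,w,w\big)\\&=4\delta(w)|Aw|^2+4\delta(Aw)A(w),\end{aligned}\tag{C5}$$
$$\langle(C-h_n)(y\circ y)+4y\circ Cy,\;y\circ y\rangle=C(y)G(y)+2B(n,y)\psi(y).\tag{C6}$$

These are obtained as follows.

- (F0) and (F1) at $x$ give (C1).
- (F2) at $x$, on $(n,n)$, $(n,w)$ and $(w,w)$, gives the first line of (C2) and (C3).
- (F3) at $x$ with $z=tn+w$ gives, in degrees $2,1,0$ in $t$, the second line of (C2), (C4) and (C5).
- (F1) at $y$, paired with $n$, gives (C6).

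By (C1), $\psi$ is harmonic and $\operatorname{tr}A_x=0$. By (C1) and (C2), $G(\Pi,\cdot)=0$.

On $\Pi+\mathbb Rn$ we have $T=3tQ$, where $Q(x+tn)=P(x)+\alpha(x)t+\varepsilon t^2$. Also $h=2Qn+\sigma n+\delta$, where $\sigma=\varepsilon+\tau$. Reducing (F0) modulo $Q$ on this space shows that
$$4(Q^3-\sigma Q^2)(y)+t\big[T(y,\delta,\delta)+(\alpha(y)+(\varepsilon-\tau)t)|\delta|^2\big]\ \text{ is a multiple of }Q(y).\tag{C7}$$

Suppose $\Pi$ is round and $\alpha=0$. For unit $x$, (C3) and (C7) give
$$\{A,C\}=(1-\tfrac\tau2)A-2A^3,\qquad\langle A\delta,\delta\rangle=0.\tag{C8}$$
Hence $C$ commutes with $A^2$. If $Cw=cw$ and $A^2w=\rho^2w$, then $CAw=c'Aw$, where $c+c'=1-\frac\tau2-2\rho^2$.

Suppose also $\delta=0$. Then (C7) gives
$$\varepsilon(1-\varepsilon)(1-\tau)=0.\tag{C9}$$
By (F3) at $n$, the form $\psi$ can be nonzero on a triple of $C$-eigenvectors only if their eigenvalues satisfy
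$$R(\lambda_1,\lambda_2,\lambda_3):=4H-(6\varepsilon+4\tau)\textstyle\sum\lambda_i-3B(n)=0.\tag{C10}$$
If moreover $\varepsilon=1$, then $y=x+in$ satisfies $y^2=2iy$. Now (F1) and (F2) at $y$ give
$$M(M-1)(M-\tau)=0,\qquad M=C|_W-iA.\tag{C11}$$

### 2.3. Two-dimensional subalgebras

Call a real two-dimensional subalgebra $S$ *regular* if $h\in S$, if $\operatorname{tr}L_y|_S=h(y)$ for $y\in S$, and if $T|_S$ vanishes on three distinct non-isotropic complex lines. We call these the *root lines*. Each real root line is critical, with $\delta=0$ and, after rescaling, $\tau=1$.

**Lemma 1.** *If $S$ is regular, then $S^\perp$ is an orthogonal sum of subspaces of the following two kinds, invariant under $B$ and all $L_y$ with $y\in S$.*

1. *Lines on which $L_y=a(y)$, for a linear form $a$ called the weight. Either $a=0$ and $B$ vanishes on the line, or $\ker a$ is a root line. In the latter case, in the notation of that root line, $a=kt$ with $4(k-1)(k-\varepsilon)=\alpha^2$, and $B$ acts as $k(4k-1)/3$.*
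2. *Planes on which $L_y$ is traceless, $4L_y^2=B(y)$ and $T(y)B=B(y,y^2)$. These occur only if $h=0$.*

*If $T$ is nonzero on vectors of weights $a_1,a_2,a_3$, then for all $y\in S$*
$$4H(a_1(y),a_2(y),a_3(y))-4h(y)\textstyle\sum a_i(y)+2\sum a_i(y^2)=3B(y).\tag{2.3}$$

*Proof.* By Cayley–Hamilton and (F0), $B(y)=-\det L_y|_S$ and $y^3-h(y)y^2=B(y)y$. By (F1), $B$ preserves $S$. On $S^\perp$, (F2) becomes
$$4L_y^3-4h(y)L_y^2+2\{L_y,L_{y^2}\}-B(y)L_y=T(y)B,\tag{2.4}$$
and (F3) gives (2.3). At any root line, real or not, write $y=\xi x+tn$. Then
$$y^2=(2\xi t+\alpha t^2)x+(\xi^2+2\alpha\xi t+3\varepsilon t^2)n,\qquad B(y)=\xi^2+\alpha\xi t+(\alpha^2-3\varepsilon)t^2.$$

At a real root line, (C3) shows that $C$ preserves $\ker A$, and that $C-\frac14-\alpha A+A^2$ anticommutes with $A$. So irreducible invariant subspaces have dimension at most two.

On an irreducible plane, $1,L_x,L_{x^2}$ are independent for each root $x$. By (2.4), $\{L_x,L_{x^2}\}$ is a polynomial in $L_x$, which for $2\times2$ matrices forces $\operatorname{tr}L_x=0$. So every $L_y$ is traceless. The traceless part of (2.4) at the three roots gives $4L_y^2=B(y)$. The scalar part gives $B(x,x^2)=h(x)B(x)$, that is, $\alpha/2=\alpha$. So $h$ vanishes on every root line, and $h=0$.

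On a line, (2.4) reads $a(y)E(y)=T(y)B$, where $E=4a^2-4ha+4a(y^2)-B(y)$. Let $a\ne0$. If $E\neq0$, then $a$ divides $T|_S$. Suppose $E=0$. Choose an orthonormal basis with $4a=le_1$, and put $(p,q,r,s)=(T_{111},T_{112},T_{122},T_{222})$. Then $E=0$ reads
$$qs=r(r-l),\qquad ps=q(r-l)+ls,\qquad pr=q^2+lr-l^2/4.$$
Computing $prs$ in two ways gives $s=0$, so again $a$ divides $T|_S$. Substituting $a=kt$ gives the stated formulas. ∎

## 3. Harmonicity

Throughout this section $f$ is essential, irreducible and minimal, and **we assume $h\ne0$**. We construct a critical plane from a complex singular point, and then show that this plane cannot exist.

### 3.1. Singular points

**Lemma 2.**

1. *For each $v\in V_{\mathbb C}$, the flow of $X_v(x)=(L_x^2-h(x)L_x-\frac34B(x))v$ preserves $Z$.*
2. *If $e\in Z$ is real and nonzero, then $B(e)\ne0$.*
3. *If $e\in Z$ and $B(e)\neq0$, then $\operatorname{rank}L_e\ge3$ and $a\ne b$. Up to interchanging $a$ and $b$, their multiplicities $p,q$ satisfy either $p,q\ge2$ and $a/b<0$, or $q=0$, $p\ge3$ and $b=(p-1)a$.*
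4. *Let $e\in Z$ be real, and let $U$ be an eigenspace of $L_e$ for a nonzero eigenvalue. Then there is $l\in V$ with $u^2=|u|^2l+2l(u)u$ on $U_{\mathbb C}$.*

*Proof.* (1) Along the flow, $(x^2)'=2L_xX_v(x)$. By (F2) this is a homogeneous linear differential equation for $x^2$.

(2) Suppose $B(e)=0$. Since $L_e\neq0$ has trace $h(e)$, (2.1) gives $L_e=a\,u\odot u$ with $|u|=1$. Let $\chi=T|_{u^\perp}$. Pairing (F1) at $w\in u^\perp$ with $e$ gives
$$-a|\nabla\chi(w)|^2=18\chi(w)B(e,w).$$
So $\chi$ has no regular real zero, and hence $\chi=l^3$ for a linear form $l$. Irreducibility gives $l\ne0$. Thus $B(e,w)=-\frac12a|l|^2l(w)$. But (2.2) on $(w,u,u)$ gives $B(e,w)=-\frac23a|l|^2l(w)$, a contradiction.

(3) First, $Z$ has codimension at least three. Suppose not. A general plane section of the projective cubic is irreducible, so it has at most one singular point. The codimension-two part of $Z$ is therefore a single linear space $K$, which is real. The map $z\mapsto L_z$ embeds its real points in the symmetric operators on the plane $K^\perp$. By (2) and (2.1), the image contains no operator of rank one. So $\dim K\le2$ and $N\le4$. Minimal cones in $\mathbb R^3$ are planar, and for $N=4$ the form $f$ is Lawson's harmonic cubic [P], [W]. Both contradict our assumptions.

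If $B(e)\neq0$, the vectors $X_v(e)$ span $\ker L_e$. By (1), $\dim Z\ge\dim\ker L_e$, so the rank is at least three. If $a=b$, the trace $2a$ would force rank two. The rest follows from the trace relation $(p-1)a+(q-1)b=0$.

(4) By (3), $\omega(a,a,\lambda)\neq0$ for all eigenvalues $a\neq0$ and $\lambda$ that occur. Apply (2.2) to $(u,u,z)$. ∎

**Lemma 3.** *There is a critical plane with the following property, which we call extremality. Suppose it is round, and $e=(x_1+ix_2)/\sqrt2$ for an orthonormal basis $x_1,x_2$. Then every holomorphic curve $e+sz+O(s^2)$ in $Z$, with $z\in W_{\mathbb C}$, satisfies*
$$\|A_{\bar e}z\|^2+\langle Cz,\bar z\rangle\le\|z\|^2.\tag{3.1}$$

*Proof.* First, $Z\neq\{0\}$. Otherwise the components of $x^2$ form a regular sequence, and the syzygy (F0) is a Koszul syzygy:
$$(L_x-h(x))x^2-B(x)x=\Omega(x)x^2,$$
with $\Omega(x)$ skew and linear in $x$. So $B$ lies in the socle of the Jacobian ring. That socle has degree $N\ge3$, so $B(x)=\langle v,x^2\rangle$ for some $v$. There are no linear syzygies, so $L_x=h(x)+x\odot v$. Then $|x|^2$ divides $T$, a contradiction.

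Next, some $e\in Z$ has $e\bar e\neq0$. If $e\bar e=0$, the real and imaginary parts of $e$ lie in $Z$. So we may suppose that $Z$ has a real point $e_0\ne0$. In Lemma 2(4) take an isotropic $u\neq0$, with eigenvalue $a$. Then $e=u-l(u)e_0/a$ lies in $Z$, and $\langle e\bar e,e_0\rangle=a\|u\|^2\ne0$.

Now maximize $|e\bar e|$ over $e\in Z$ with $\|e\|=1$. Rescale $f$ so that $n=e\bar e$ is a unit vector. Let $\Pi$ be spanned by $\operatorname{Re}e$ and $\operatorname{Im}e$. Then $n\perp\Pi$, and $x^2=P(x)n$ on $\Pi$ with $P$ positive definite. Put $\varrho=|e|^2$, so that $|\varrho|<1$. Write
$$en=k+\alpha(e)n+\gamma,\qquad k=Pe=\frac{e-\varrho\bar e}{1-|\varrho|^2},\qquad\gamma\perp\Pi+\mathbb Rn.$$
Apply (2.1) to $\bar e$, and pair with $\bar e$ and with $n$. This gives $h(e)=\alpha(e)$ and $\frac34B(e)=|k|^2+|\gamma|^2$.

By Lemma 2(1), we may vary $e$ in $Z$ in the direction $v=X_{\bar e}(e)=k+\gamma-\frac34B(e)\bar e$. Stationarity gives $\langle v,\bar en\rangle=\langle v,\bar e\rangle$, which reduces to
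$$\|\gamma\|^2=-\bar\varrho\,\langle\gamma,\gamma\rangle.$$
Hence $\gamma=0$, and $\Pi$ is critical. Inequality (3.1) is the second-order condition for the maximum, averaged over $\arg s$. ∎

### 3.2. Three exclusions

**Lemma 4.** *A critical plane that is not round has $\delta=0$.*

*Proof.* Take $e\in\Pi_{\mathbb C}\setminus\{0\}$ with $P(e)=0$. Then $e\in Z$, and $\frac34B(e)=|Pe|^2=-|e|^2\det P\neq0$. By Lemma 2(3), $A_e$ is nonzero and diagonalizable. It is traceless, so the multiplicities of $a,b$ on $W_{\mathbb C}$ satisfy $p'a=-q'b\ne0$.

By (C2), $A_e^2\delta=0$. So $A_e\delta=0$ and $B(e,\delta)=0$. By (2.2), the form $\psi(\delta,\cdot,\cdot)$ is scalar on the $a$-, $b$- and $0$-eigenspaces of $A_e$, with values $|\delta|^2a/(a-b)$, $|\delta|^2b/(b-a)$ and $0$. Its trace is $2p'a|\delta|^2/(a-b)$. This vanishes because $\psi$ is harmonic. ∎

**Lemma 5.** *Every critical line or plane has $n^2\neq0$.*

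*Proof.* Suppose $n^2=0$. Then $h$ and $B(n,\cdot)$ vanish on $n^\perp$. By (2.2) at $e=n$ and Lemma 2, the only possible eigenvalue types of $\psi$ are
$$(a,b,0),\qquad(a,0,0),\qquad(b,0,0).\tag{3.2}$$
Let $u,v,w\in n^\perp$ have eigenvalues $a,b,0$, and let subscripts denote eigenspace components. Then (C6) gives
$$b|(w^2)_a|^2+a|(w^2)_b|^2=0,\tag{3.3}$$
$$\begin{aligned}\tfrac14G(w)|u|^2&=|(uw)_b|^2+(1-b/a)|(uw)_0|^2,\\ \tfrac14G(w)|v|^2&=|(vw)_a|^2+(1-a/b)|(vw)_0|^2.\end{aligned}\tag{3.4}$$
Irreducibility gives $\psi\neq0$. So by (3.3) both $a$ and $b$ occur, and $a/b<0$.

Take the Laplacian of (3.3) in $w$. Since $\psi$ is harmonic, we get
$$b\sum|(u_iw)_0|^2+a\sum|(v_jw)_0|^2=0$$
for orthonormal bases $u_i$, $v_j$ of the two eigenspaces. Summing (3.4) over these bases gives $(p-q)G(w)=0$. If $p=q$, then $a+b=0$ and $h=0$. Otherwise $G(w)=0$ for all $w$, and (3.4) gives $\psi=0$. Both are contradictions. ∎

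**Lemma 6.** *There is no regular subalgebra.*

*Proof.* Let $S$ be regular. Since $h\neq0$, Lemma 1 splits $S^\perp$ into weight spaces. The weights sum to zero, counted with multiplicity.

*Step 1: a fixed real root line.* Put $K=\ker A$. By (C4), $G=0$ on $K$. By (C3), a weight $p\xi+rt$ with $p\neq0$ satisfies
$$r=\tfrac14+\alpha p-p^2.\tag{3.5}$$
For weights $kt$, $k't$, $p\xi+rt$, the coefficients of $\xi^2$ and $\xi t$ in (2.3) therefore give
$$\begin{cases}r=k+k'-1,\quad4p(3k+3k'-2-3\varepsilon)=3\alpha&\text{if }p\ne0,\\k+k'+r=\frac32,\quad\alpha=0&\text{if }p=0.\end{cases}\tag{3.6}$$

Suppose $\alpha\neq0$, and let $w,w'\in K$ have weights $kt,k't$. Then (C6) at $w$ gives $(6k-2-3\varepsilon)|w\circ w|^2=0$, so $w\circ w=0$ by (3.6). Next, (C6) at $w+w'$ gives $(3k+3k'-2-3\varepsilon)|w\circ w'|^2=0$. Hence $K\circ K=0$. Moreover $K$ has at most one nonzero weight. Otherwise vectors of two such weights would span a critical plane contradicting Lemma 4.

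*Step 2: at least two root lines are kernels of weights.* Otherwise $A=0$ at some real root line. Since $\psi\ne0$, (3.6) gives $\alpha=0$ and three numbers in $\{0,1,\varepsilon\}$ with sum $\frac32$. The weights sum to zero, so $\varepsilon<0$. The triple must be $(1,1,-\frac12)$. But then (C6) gives $4|w\circ w|^2=0$ for every $w$ of weight $t$, a contradiction.

So all three root lines are real. Let $Y_i$ be the sum of the weight spaces whose weights have the $i$-th root line as kernel. At most one root line has $\alpha=0$. At such a line $\varepsilon<0$, so $3k+3k'\neq2+3\varepsilon$ for $k,k'\in\{1,\varepsilon\}$. In all cases, therefore, $T(Y_i,Y_i,Y_j)=0$ for $i\ne j$.

Number the lines so that $Y_2\neq0$ and $\alpha\ne0$ at lines 2 and 3. Work at line 2. Take a unit $w\in Y_2$, of weight $kt$. Then $k\ne0,1$, and multiplication by $w$ interchanges $Y_1$ and $Y_3$.

*Step 3: no nonzero weight vector $v$ in $Y_1$ or $Y_3$ has $wv=0$.* Suppose one does, with weight $p\xi+rt$. Apply (C3) and (C4) for the critical plane spanned by $x,w$ to $v$. This gives
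$$r=k-\tfrac34,\qquad4p^2(3r+1-3\varepsilon)=3\alpha p.$$
Together with (3.5) and $4(k-1)(k-\varepsilon)=\alpha^2$, these imply
$$k=1+\tfrac32p^2,\qquad\alpha p=\tfrac52p^2,\qquad\varepsilon=\tfrac32p^2-\tfrac1{24}.$$
Since $p\xi+rt$ divides $\xi^2+\alpha\xi t+\varepsilon t^2$, we get
$$0=r^2-\alpha pr+\varepsilon p^2=\tfrac1{12}p^2+\tfrac1{16},$$
which is impossible.

*Step 4.* The space $Y_3$ has at most one weight. By (2.3) evaluated on line 1, at most one weight space of $Y_1$ pairs nontrivially with $w$ and $Y_3$. So by Step 3, $Y_1$ and $Y_3$ are single weight spaces of the same positive dimension. Since $\operatorname{tr}A=0$, their weights have $\xi$-coefficients $p$ and $-p$. Now (3.5) and the coefficient of $\xi^2$ in (2.3) give $k=1$, a contradiction. ∎

### 3.3. Critical planes

**Lemma 7.** *Every critical plane is round, has $\alpha=0$, and has $A_x\neq0$ for some $x$.*

*Proof.* **Suppose $\Pi$ is not round.** By Lemma 4 and (C7), $\Pi+\mathbb Rn$ is a subalgebra, and $Q^3-\sigma Q^2$ is a multiple of $Q$.

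If $Q$ is invertible, it has exactly two eigenvalues, and their sum is $\sigma$. Choose an eigenvector for each, so that their span contains $n$. This span is a regular subalgebra: its root lines are distinct because $P$ and $Q$ are invertible, and non-isotropic because the eigenvalues differ. This contradicts Lemma 6.

Otherwise choose $e_0\in\ker Q$ with $t(e_0)=1$. Then $e_0\in Z$, and $L_{e_0}=Q$ on $\Pi+\mathbb Rn$. By Lemma 5, $Qn\ne0$. So $Q$ has a unit eigenvector $u_0$ with eigenvalue $a\neq0$ and $t(u_0)\neq0$. Since $u_0^2=an+2at(u_0)u_0$, Lemma 2(4) holds with $l=an$.

Choose an isotropic $u=u_0+iu_1$ in the $a$-eigenspace of $L_{e_0}$, and put $e=u-t(u)e_0$. Then
$$e^2=0,\qquad eu=at(u)u,\qquad h(e)=2at(u)\neq0.$$
So the two roots in (2.1) are equal and nonzero, contradicting Lemma 2(3).

**Suppose $\Pi$ is round and all $A_x$ vanish.** Then $G=0$. By (C5), $\psi$ involves only triples of $C$-eigenvalues with sum $s=2-\tau/2$. So $2y\circ Cy=(s-C)(y\circ y)$. Split (C6) by homogeneity under the one-parameter group generated by $C$. For every $\nu$ we get
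$$(2s-h_n-\nu)\,|(y\circ y)_\nu|^2=2B(n,y_{s-2\nu})\,\psi(y).$$
The form $\psi$ is nonzero and harmonic. If $l\psi$ were semidefinite for a linear form $l\ne0$, then $\psi=lD$ with $D$ semidefinite. Harmonicity would give $(\operatorname{tr}D)l+2Dl=0$, which is impossible.

So $B(n,\cdot)=0$ on $n^\perp$, and $\psi$ is supported on the eigenspace of $\nu=2s-h_n$. Hence $\nu=s/3$. An eigenvector $w\in W$ with any other eigenvalue $c$ has $c\neq0$, since otherwise $w\in Z$ and $L_w$ has rank at most one. It then spans a critical plane with any unit $x\in\Pi$, so $c=1$.

Therefore $\tau=k+r(4-\tau)/6$ for integers $k\ge2$ and $r\geq1$. This gives $\tau>2$ and $\nu<\frac13$. By (C2), $(C-\frac\tau2)(\alpha+\delta)=0$, so $\alpha=\delta=0$. But $3\varepsilon=5\nu-\tau<0$, contradicting (C9).

**Suppose $\Pi$ is round and $\alpha\neq0$.** Restricting (C7) to $\Pi$ shows that $(2-\tau)\alpha\odot\alpha$ is scalar, so $\tau=2$. Put $A=A_e$ with $e=(x_1+ix_2)/\sqrt2$. Then (C3) gives $A^3=\alpha(e)A^2$. Since $\operatorname{tr}A=0$, it follows that $A^2=0$. Then (C4) gives $ACA=0$. Differentiating (C3) at $e$ in the direction $\bar e$ gives
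$$AA^*A-\alpha(e)\{A,A^*\}+\{A,C\}=0,$$
where $A^*=A_{\bar e}$ is the Hermitian adjoint. Multiplying by $A$ gives $AA^*A=0$. So $A=0$, which was excluded above. ∎

From now on, $\Pi$ is the extremal plane of Lemma 3.

**Lemma 8.** *$A_x\delta=0$ for all $x\in\Pi$.*

*Proof.* For unit $x$ and $A=A_x$ we need three more identities:
$$\{A,C\}\delta=(\varepsilon+\tau-1)A\delta,\tag{3.7}$$
$$\psi\big((\{A,C\}+(1-h_n)A)w,w,w\big)+2\psi(w,Cw,Aw)=\tfrac32B(n,w)A(w),\tag{3.8}$$
$$\psi(A\delta,w,w)+2\psi(\delta,w,Aw)=\langle\Phi(A,C)w,w\rangle.\tag{3.9}$$
Here $\Phi$ is a noncommutative polynomial whose form does not matter. These are the parts linear in $x$ of, respectively, the $W$-component of (F1) at $n+x$, (C6) at $w+x$, and (F2) at $n+x$ evaluated on $w$.

Suppose the lemma fails. By (3.7) and (C8), $A_x^3\delta=\rho^2A_x\delta$, where
$$4\rho^2=4-3\tau-2\varepsilon>0.$$
By (C2), $\delta_1=A_x^2\delta/\rho^2$ does not depend on the unit vector $x$. So $\delta_0=\delta-\delta_1$ is killed by every $A_x$.

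Let $dw\neq0$ be the component of $\delta_1$ in an eigenspace of $C$, with $|w|=1$ and $Cw=cw$. Then $A_x^2w=\rho^2w$, and $A_xw$ has eigenvalue $c'=\varepsilon+\tau-1-c$. Call $w$ *good* if $\langle A_xw,w\rangle=0$ for all $x$. This is automatic if $c\ne c'$.

*Step 1: the linear system for a good $w$.* Fix an orthonormal basis $x_1,x_2$. Put $A=A_{x_1}$ and $z^*=Az/\rho$. Set
$$g=\frac{c-\varepsilon}{\rho^2},\qquad g'=\frac{c'-\varepsilon}{\rho^2},\qquad\kappa=1-\frac{2c+\tau}{4\rho^2},\qquad\kappa_1=\kappa+g-g',\qquad\beta=\frac{3B(n,w)}{2d\rho^2}.$$
By (C2),
$$4\beta=6\kappa-6g'+3g-8.\tag{3.10}$$
Let $p=\psi(w,w,w)$ and $r=\psi(w,w^*,w^*)$. Polarizing (C5) and (3.8) gives
$$\kappa_1p+3r=3d,\quad(\kappa+2)r+p=3d,\quad g'r=0,\quad gp+(g+g')r=\beta d.\tag{3.11}$$

Let $w_2=A_{x_2}w/\rho$. Let $v$ be a normalized component of $w_2$ with $A^2v=m\rho^2v$. By (C4) at $x_1$ and at $x_2$,
$$Gv=8\rho^4m(m_0+1-m)v,\qquad Gw_2=8\rho^4m_0w_2,\qquad m_0=2-\kappa+g'.$$
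So $m\in\{1,m_0\}$.

Since $\{A_{x_1},A_{x_2}\}w=0$, we have $w_2\perp w,w^*$ and $\langle Aw_2,w_2\rangle=0$. The vector $v^*$ has $C$-eigenvalue $c+2(1-m)\rho^2$, which equals $c'$ for at most one $m$. It follows that $w,w^*,v,v^*$ are mutually orthogonal.

Put $p'=\psi(w,v^*,v^*)$, $r'=\psi(w,v,v)$, $s=\psi(w^*,v,v^*)$ and $k=g+2-2m$. Polarize (C5) on these three triples. Polarize (3.8) on $(w^*,v,v)$, $(w^*,v^*,v^*)$ and $(w,v,v^*)$. We obtain
$$\begin{aligned}
&\text{(a)}\ \ \kappa_1p'+m^2r'+2ms=m^2d,&&\text{(d)}\ \ g'r'+2(1-m+g')s=0,\\
&\text{(b)}\ \ (\kappa+2m-2)r'+p'+2s=md,&&\text{(e)}\ \ kp'+m(k+g'+2-2m)s=0,\\
&\text{(c)}\ \ (\kappa+2m-1)s+p'+mr'=md,&&\text{(f)}\ \ (k+g')(s+mr')+2kp'=m\beta d.
\end{aligned}$$
If $m=m_0$, then (b), (c) and (d) give
$$(1-m+3g')s=0.\tag{3.12}$$
If only $m=1$ occurs, then $v=w_2$, and the first equation of (3.11) for $x_2$ gives $r'=r$.

*Step 2: $g'=0$.* Otherwise (3.11) gives $r=0$, $\kappa_1=1$ and $\beta=3g$. By (3.10), $g=-\frac2{15}$ and $m_0=\frac{13}{15}$.

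If only $m=1$ occurs, then $r'=s=0$ and $p'=d$, contradicting (e). So take $m=\frac{13}{15}$. If $s=0$, then $r'=0$ and $p'=md$, again contradicting (e). Hence $g'=-\frac2{45}$ and $\kappa=\frac{49}{45}$ by (3.12). Now (d) and (e) give $r'=4s$ and $p'=-\frac83ms$. Then (a) gives $md=\frac{14}5s$, while (c) gives $md=\frac{134}{45}s$. This is impossible.

*Step 3: only $m=1$ occurs.* Suppose $m=m_0\ne1$. Then $s=0$ by (3.12).

If $m=0$, then $c'=\varepsilon=1$, because $2\rho^2m_0=c'+1-2\varepsilon$. The vector $z=A_e^2v$ is nonzero, since $Av=0$ but $\langle A_{x_2}^2v,w_2\rangle\neq0$. It equals $X_v(e)$, so it is tangent to a curve in $Z$. Also $Cz=z$ and $A_{\bar e}z\neq0$. This contradicts (3.1).

If $m\neq0$, then (c), (e) and (f) give $\beta=k$. By (3.10), $g=-2\kappa$ and $\beta=-2$. Eliminating $p,r$ from (3.11) gives $\kappa^2-4\kappa+3=0$. So $m=\pm1$, which is impossible.

*Step 4.* By Step 2, every good component has $c=\tau-1$ and $c'=\varepsilon$. At most one other component can occur, and it has $c=c'$. It would be the only contribution to $\langle A_x\delta,\delta\rangle=0$, so it would be good too. Hence $\delta_1=dw$ with $w$ good.

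By Step 3 for both orderings of the basis, $A_e^2=0$ on the span of $w,w^*,v,v^*$. For $z$ in this span, (C5) at $e$ gives $\psi(\delta_0,A_ez,A_ez)=0$. Thus the quadratic form $\psi(\delta_0,\cdot,\cdot)$ takes equal values on $w,v^*$, and equal values on $w^*,v$.

The pairs $(w,w^*)$ and $(v^*,v)$ carry the same action of $A$ and $C$. Put $X=r-s$ and $Y=p-p'$. Polarizing (3.9) on the two pairs and subtracting gives $X+Y=0$. Meanwhile (3.11) and (a)–(e) give
$$\kappa_1Y+2X=Y+2X=2d,\qquad(\kappa-1)X=0,\qquad g(X+Y)=\beta d.$$
Hence $\kappa=\kappa_1=1$ and $g=\beta=0$. This contradicts (3.10). ∎

**Lemma 9.** $\delta=0$.

*Proof.* Suppose $\delta\neq0$. Write $\delta=\sum\delta_c$ in $C$-eigenvectors, and put $s=2-\tau/2$. Every $A_x$ kills every $\delta_c$. For unit $x$, (C5) shows that $\delta_c\circ\delta_{c'}$ lies in the $(s-c-c')$-eigenspace of $C+2A_x^2$. By (F1) at $n$, $\delta\circ\delta$ lies in the span of the $\delta_c$.

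Choose $c$ farthest from $s/3$, and write $\delta_c=dw$ with $|w|=1$. If $c\neq s/3$, then $s-2c$ is farther still, so $w\circ w=0$. If $c=s/3$, then $\delta=dw$. In both cases $w\circ w=pw$ for some $p$.

Suppose $p=0$. If $c\neq0$, then $x,w$ span a critical plane with $\alpha\ne0$, contradicting Lemma 7. If $c=0$, then $w\in Z$ and $wn=h(w)n\neq0$. By (2.1), $B(w)=0$, contradicting Lemma 2(2).

So $p\neq0$, $\delta=dw$ and $\tau=4-6c$. From (C2), (C4), and (F2) at $n$ evaluated on $x$,
$$\begin{gathered}B(n,w)=(c-\tfrac\tau2)d,\qquad3B(w)=4c^2-\tau c+2pd,\\3B(n)=4-4\tau-4\varepsilon-5\tau\varepsilon+2d^2.\end{gathered}$$
Put $j=2c-1$ and expand (F0) at $tn+w$. The coefficients of $1,t,t^2,t^4$ give
$$\begin{aligned}3p^2&=5pd-1+j^2,&(3+11j-6\varepsilon)p&=8jd,\\3pd-d^2&=6j(2\varepsilon-1-2j),&pd+d^2&=1+6j-7j^2-12j\varepsilon.\end{aligned}$$
Hence
$$4pd=1-19j^2,\qquad12p^2=1-91j^2,\qquad4d^2=3-97j^2+64j^2d/p.$$
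These imply $j^2(1-64j^2)=0$. Since $p^2>0$, we get $j=0$. So $c=\varepsilon=\frac12$, $d=3p$ and $d^2=\frac34$. Then $e_0=n-2dw$ lies in $Z$, with $e_0x=x$ and $h(e_0)=1$. This again contradicts Lemma 2(2). ∎

### 3.4. End of the proof of harmonicity

We now have $\alpha=\delta=0$, and $\varepsilon\neq0$ by Lemma 5. If $\varepsilon\neq1$, then $\tau=1$ by (C9). In that case $x,n$ span a regular subalgebra, contradicting Lemma 6. So $\varepsilon=1$, and $\tau\ne-3$ because $h\ne0$.

By (C11), $\tau=2+k_1+k_2\tau$ for integers $k_i\ge0$. So $\tau\geq2$ or $\tau<0$.

Take a unit $x$ with $A=A_x\ne0$. By (C8) and (C11), $\operatorname{im}A$ splits into planes on which $A^2=\rho^2>0$ and $A$ interchanges two $C$-eigenvectors, with eigenvalues $c<c'$. On such a plane $M$ is not scalar, so its eigenvalues $\mu_1,\mu_2$ are two of $0,1,\tau$. Then $2\rho^2=1-\frac\tau2-\mu_1-\mu_2$, which forces $\tau<0$. The numbers $c,c'$ are the roots of $(\lambda-\mu_1)(\lambda-\mu_2)=\rho^2$, that is, of one of
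$$\lambda^2-\lambda+\tfrac\tau4,\qquad\lambda^2-\tau\lambda+\tfrac{3\tau}4-\tfrac12,\qquad\lambda^2-(1+\tau)\lambda+\tfrac{7\tau}4.$$
In each case $c'>\frac12$ and $2\rho^2+c'>1$.

For negative $\tau\ne-3$, these polynomials are pairwise coprime and do not vanish at $0,1,\tau$. So $A_x^2$ is a function of $C$ that does not depend on the unit vector $x$. Thus $A_e^2=0$.

Take a real $w\ne0$ with $Cw=cw$, and put $z=A_ew$. Then $ez=0$ and $z^2\in W_{\mathbb C}$. We claim that $z^2=0$.

Otherwise $\psi(y,z,z)\ne0$ for some $C$-eigenvector $y\in W$, with eigenvalue $\nu$. By (C5),
$$\psi(y,z,z)=-2\psi(w,z,A_ey).$$
So $A_ey\neq0$. Let $\nu'\ne1$ be its eigenvalue. Then (3.8) at $e$, polarized on $(w,z,y)$, gives
$$c+3c'+\nu-\nu'=2+\tau.$$
By (C10), $R$ vanishes on $(1,c,c')$ and on $(\nu',c,c')$. Subtracting gives $1+c+c'+\nu'=\tau+\frac32$. Hence $R$ also vanishes on $(1,\nu',c)$ and $(1,\nu',c')$. Since $R(1,\nu',\nu)=0$, we get $\nu\in\{c,c'\}$, and therefore $\{\nu,\nu'\}=\{c,c'\}$.

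So either $2(c+c')=2+\tau$ or $4c'=2+\tau$. Both are impossible, because $c+c'\in\{1,\tau,1+\tau\}$, $\tau<0$ and $c'>\frac12$. This proves the claim.

The line $e+sz$ therefore lies in $Z$. Now (3.1) gives $2\rho^2+c'\le1$, a contradiction. **Hence every irreducible minimal cubic is harmonic.** ∎

## 4. Harmonic cubics

Let $f$ be essential, irreducible and minimal, so that $h=0$. We show that $f$ is radial or belongs to row 6. We use two known results.

**Fact A** ([T1, Theorem 3 and Propositions 3.1, 3.2, 3.4, 4.2]; see also [NTV, Ch. 6]). An irreducible radial cubic is congruent to a cubic in row 1, a cubic in row 2, or a cubic
$$f=\det x+\tfrac12\langle A_xm,m\rangle+\tfrac16\psi(m)\quad\text{on }J\oplus M,\tag{4.1}$$
with the following properties.

- $M=U\oplus E$, with $\dim U=k$ and $\dim E=2k+3d$.
- $A_1=-2$ on $U$, $A_1=1$ on $E$, and $A_\eta U\subset E$ for $\eta\in J_0$.
- $\psi$ is linear in $U$ and quadratic in $E$.
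- If $d=1$, then $k\in\{0,1,2,4\}$.

The *type* of (4.1) is $(k,3d+2)$. Moreover, a harmonic radial cubic with $N>2$ belongs to row 2 if $-\frac12$ is not an eigenvalue of $L_c$ for some nonzero idempotent $c$.

**Fact B** (see [J]). A unital Jordan homomorphism from $J$ to the symmetric operators on $\mathbb R^{3d}$ exists only for $\mathbb F\neq\mathbb O$. It is then orthogonally equivalent to the natural action on $\mathbb F^3$.

Maximize $|x^2|$ over unit vectors with $T(x)=0$. The maximum is positive, and there $x^3\in\operatorname{span}(x,x^2)$. So $\mathbb Rx$ is a critical line, with $\alpha=\delta=0$ and $\tau=-3\varepsilon$. The second-order condition is $C+2A^2\le1$ on $W$. By (C9), $\varepsilon\in\{1,0,-\frac13\}$.

**Case $\varepsilon=1$.** On $\operatorname{im}A$ we would have $c+c'+2\rho^2=\frac52$, contradicting the second-order condition. So $A=0$. By (C11), $C$ has eigenvalues in $\{0,1,-3\}$. By (C5), $\psi$ requires triples with sum $\frac72$. So $\psi=0$, contradicting irreducibility.

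**Case $\varepsilon=0$.** Here $n\in Z$, with roots $a=1$ and $b=-1$. So (3.2) and (3.4) hold as before. Thus $A$ pairs the $C$-eigenvalues $(0,0)$, with $\rho^2=\frac12$, or $(0,-1)$, with $\rho^2=1$. By (C4), $B=\frac43$ except on $\ker A\cap\ker C$, where $B=G=0$. For $w$ in that space, (3.2) and (3.4) give $L_w=0$. So $w=0$, and $f$ is radial.

**Case $\varepsilon=-\frac13$.** Now $S=\operatorname{span}(x,n)$ is regular. Its root lines have unit normals $n_1,n_2,n_3$ at mutual angles $2\pi/3$. By Lemma 1, $S^\perp$ consists of:

- spaces $Y_i$ of weight $n_i$, on which $B=1$;
- spaces $Y_i'$ of weight $-n_i/3$, on which $B=\frac7{27}$;
- a space $Y_0$ of weight zero;
- planes on which $B=1$ and each $L_{n_i}$ has eigenvalues $\pm\frac12$.

At any $n_i$, write the eigenvalues of $C$ as $\mu/6$, with $\mu\in\{6,\pm3,-2,1,0\}$. Then (C10) reads $(\sum\mu_j-3)^2+\sum\mu_j^2=63$. Its solutions are
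$$(6,-3,-3),\ (6,3,-3),\ (3,3,3),\ (3,-3,-3),\ (6,1,1),\ (-3,-2,1).\tag{4.2}$$
None contains $0$, so $Y_0=0$ because $f$ is essential. If $Y'=\bigoplus Y_i'$ vanishes, then $f$ is radial.

Suppose $0\ne y\in Y_1'$, and work at $n_1$. By (4.2), $y\circ y=0$. For $z$ with eigenvalue $\lambda\in\{\pm\frac12,\frac16\}$, (C6) gives
$$4\big\langle(C+2\lambda-\tfrac23)(y\circ z),y\circ z\big\rangle=-\tfrac13G(z)|y|^2.$$
Here $G=3B-4C^2+C$ is positive on these three eigenspaces. So multiplication by $y$ is injective on each of them.

By (4.2), the eigenvalue $\frac12$ does not occur, so there are no planes. Also $y$ gives injections in both directions between $Y_2\oplus Y_3$ and $Y_2'\oplus Y_3'$. These spaces are nonzero, since otherwise $\psi=0$.

Let $d_i=\dim Y_i$ and $d_i'=\dim Y_i'$. Harmonicity says that $d_i-d_i'/3$ is independent of $i$. Since $d_2+d_3=d_2'+d_3'$, this number is positive, so every $d_i>0$. By (4.2) at $n_1$ and $n_2$, $yY_2\subset Y_3'$. Likewise $yY_3\subset Y_2'$. So every $d_i'>0$, and the argument applies at each $n_i$. All six dimensions therefore equal one number $d$.

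By (4.2), $V_0=S\oplus\bigoplus Y_i$ is a subalgebra, and $T$ vanishes on $Y'$. The restriction of $f$ to $V_0$ is harmonic and radial. At the idempotent $-n_1$ it has no eigenvalue $-\frac12$. By Fact A, we may identify it with $\det\eta$ on $J_0$. So
$$f=\det\eta+\tfrac16\langle\pi(\eta)m,m\rangle,\qquad m\in Y'.$$

Each $\eta\in J_0$ lies in the traceless span of a Jordan frame, which is a regular subalgebra. Apply Lemma 1 to it. Since $Y'$ is the $\frac7{27}$-eigenspace of $B$, it splits into lines on which $\pi$ acts by one of the three diagonal entries. So $\pi$, extended by $\pi(1)=1$, is a Jordan homomorphism. Fact B gives row 6. ∎

## 5. Hsiang's radial problem

It remains to classify the cubics (4.1). The idea is to treat $M$ as a module over a Jordan frame.

Let $x^\#=\nabla\det x$ and $x\times y=(x+y)^\#-x^\#-y^\#$. Write $x^{[3]}$ for the Jordan cube, and $\eta*\eta'$ for the traceless part of the Jordan product. In (4.1) we have $B=\frac43$. Since $x\times x^\#=|x|^2x-x^{[3]}$, (F2) at $x\in J$ gives
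$$A_x^3+\{A_x,A_{x^\#}\}=A_{x^{[3]}}+2\det x.\tag{5.1}$$
Let $P_\eta:U\to E$ and $R_\eta:E\to E$ be the blocks of $A_\eta$. The terms linear in $t$ of (5.1) at $x=t1+\eta$ are
$$P_\eta^TP_\eta=\tfrac13|\eta|^2,\qquad R_\eta P_\eta=-2P_{\eta*\eta},\qquad R_\eta^2=R_{\eta*\eta}+2P_\eta P_\eta^T+\tfrac13|\eta|^2.\tag{5.2}$$

### 5.1. The action of a frame

Let $D=\mathbb R^3$ be the diagonal matrices, with basis $e_1,e_2,e_3$. Let $J_i$ be the off-diagonal space not involving the index $i$.

By (5.2), $P_\eta^TP_{\eta*\eta}$ is symmetric. For generic $\eta\in D\cap J_0$, the vectors $\eta$ and $\eta*\eta$ span $D\cap J_0$. So (5.2) and its polarizations give, for $\eta,\eta'\in D\cap J_0$,
$$P_\eta^TP_{\eta'}=\tfrac13\langle\eta,\eta'\rangle,\qquad R_\eta P_{\eta'}=-2P_{\eta*\eta'}.$$
Hence $1\otimes u\mapsto\sqrt3u$ and $\eta\otimes u\mapsto\sqrt3P_\eta u$ define an isometric embedding of $D\otimes U$ in $M$. On its image, $A_x=-(x\times)\otimes1$ for $x\in D$.

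On the orthogonal complement, (5.2) shows that the $A_{e_i}$ are mutually orthogonal projections. Harmonicity makes their ranks equal. Thus
$$M=(D\otimes U)\oplus E_1\oplus E_2\oplus E_3,\qquad\dim E_i=d,\qquad A_x|_{E_i}=x_i.$$

Let $y\in J_1$ and $Y=A_y$. Linearizing (5.1) at $x\in D$ gives
$$\{A_x^2+A_{x^\#}-x_1A_x,\,Y\}+A_xYA_x=(x_2^2+x_2x_3+x_3^2)Y.\tag{5.3}$$
The operator $A_x^2+A_{x^\#}$ equals $|x|^2-x_i^2$ on $e_i\otimes U$, and $x_i^2+x_i^\#$ on $E_i$. Comparing coefficients in (5.3) leaves only the following blocks of $Y$ and their transposes:
$$\begin{gathered}K_1\otimes\sigma(y)\ \text{ on }D\otimes U,\\ \pi(y):e_1\otimes U\to E_1,\qquad\mu(y):E_2\leftrightarrow E_3.\end{gathered}$$
Here $\sigma(y)$ is skew and $K_1=e_1\wedge(e_2-e_3)$, where $u\wedge v=uv^T-vu^T$. For the first block it suffices to take $x=e_1,e_2,e_3$. The cyclic permutations hold for $J_2$ and $J_3$.

The first identity of (5.2) becomes
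$$2|\sigma(y)u|^2+|\pi(y)u|^2=|y|^2|u|^2.\tag{5.4}$$
Now let $y'\in J_2$, $Y'=A_{y'}$ and $Y''=A_{y\times y'}$. The part of (5.1) trilinear in $x,y,y'$ is
$$\{A_x,\{Y,Y'\}+Y''\}+YA_xY'+Y'A_xY=(x_1+x_2)\{Y,Y'\}+(x_1+x_2+x_3)Y''.$$
For $x=e_1$, take the blocks $e_2\otimes U\to e_1\otimes U$ and $e_3\otimes U\to E_3$. For $x=e_3$, take the block $E_2\to E_1$. We get
$$\sigma(y)\sigma(y')=\sigma(y\times y')=-\sigma(y')\sigma(y),\tag{5.5}$$
$$\mu(y)\pi(y')=-\pi(y\times y'),\tag{5.6}$$
$$\mu(y')\mu(y)-\mu(y\times y')=\pi(y)\pi(y')^T.\tag{5.7}$$
The second equality in (5.5) is the transpose of the first. Identity (5.5) holds cyclically, and (5.6) holds for any two distinct indices.

### 5.2. The possible types

For fixed $y'\neq0$, the map $y\mapsto y\times y'$ is a bijection $J_1\to J_3$. So by (5.5), all $\sigma(y)$ with $0\neq y\in J_1\cup J_2\cup J_3$ have the same kernel $U_0$. Put $U_1=U_0^\perp$. The identity $y\times(y\times y')=\frac12|y|^2y'$ gives $2\sigma(y)^2=-|y|^2$ on $U_1$. By (5.4), $\pi(y)$ vanishes on $U_1$ and is injective on $U_0$.

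**We have $\dim U_0\le1$.** Let $z\in J_2$ and $u\in U_0$. Apply (5.7) to $\pi(z)u$, and use (5.6) and
$$y'\times(z\times y)+z\times(y'\times y)=\langle y',z\rangle y.$$
This gives $\pi(y')^T\pi(z)u=\langle y',z\rangle u$. So $J_2\otimes U_0$ embeds isometrically in $E_2$, which has dimension $d$.

**If $d\ge2$, then $U_1=0$.** For nonzero orthogonal $y,\tilde y\in J_1$, the operators $\sigma(y)$ and $\sigma(\tilde y)$ anticommute on $U_1$. But by (5.5), $\sigma(y)$ is a product of operators from $J_2$ and $J_3$, each of which anticommutes with $\sigma(\tilde y)$. So they also commute. Both are invertible on $U_1$, so $U_1=0$.

**If $d=1$, then $4$ divides $\dim U_1$.** Indeed, (5.5) makes $U_1$ a quaternionic vector space.

With Fact A, we conclude that $k\le1$, or else $d=1$, $k=4$ and $U=U_1$. This excludes all six open types.

### 5.3. Uniqueness

We use one more identity. Apply (F3) at $t1+\eta$ with $z=\xi+\zeta$, where $\xi\in U$ and $\zeta\in E$. The terms linear in $t$, $\eta$ and $\zeta$ give
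$$\psi(\xi,\zeta,P_\eta\xi)=0.\tag{5.8}$$

**Case $k=0$.** Here $\psi=0$, and $A$ is a Jordan homomorphism by (5.2). Fact B gives row 3.

**Case $k=1$** (also in [T1]). For a unit $\xi\in U$, the map $\eta\mapsto\sqrt3P_\eta\xi$ is an isometry from $J_0$ onto $E$. So $\psi=0$ by (5.8). The second identity of (5.2) and the symmetry of $R_\eta$ determine $R$. We get $M=J$ and $A_x=-x\times$. Hence $f=\operatorname{Re}\det(x+im)$, which is row 4.

**Case $d=1$, $k=4$.** Now $\pi=0$, so $E'=E_1\oplus E_2\oplus E_3$ is invariant under every $A_x$. By (5.2) and Fact B, it is the natural module $\mathbb R^3$. On $D\otimes U$ the action is given by a quaternion triple $\sigma_1,\sigma_2,\sigma_3$ on $U=\mathbb R^4$. Thus $A$ is unique up to isometry. It remains to determine $\psi$.

For $\zeta\in E$ write $\zeta^2=j+\varphi$, with $j\in J$ and $\varphi\in U$. The vector $j$ is determined by $A$. Pairing (F1) at $\zeta$ with $1\in J$ gives
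$$2|\varphi|^2=3(|\zeta|^4-|j|^2).\tag{5.9}$$
We have $E=E_0\oplus E'$, where $E_0=\{\sum e_i\otimes u_i:\sum u_i=0\}$. On $E'$, $j=\zeta\zeta^T$. On $E_0$,
$$|j|^2=4\sum_{i<l}\langle u_i,u_l\rangle^2+8\sum_i\langle u_1,\sigma_iu_2\rangle^2=|\zeta|^4.$$
So $\varphi$ vanishes on both summands, and $\psi$ is trilinear on $U\times E_0\times E'$.

Let $z_i\in E_i$ be unit vectors, and let $\Psi_i=\psi(z_i,\cdot,\cdot)$ on $D\otimes U$. For $x\in D$, (F3) gives
$$\{A_x^2+A_{x^\#}+x_1A_x,\,\Psi_1\}+A_x\Psi_1A_x=(x_2^2-x_2x_3+x_3^2)\Psi_1.$$
Taking $x=e_1,e_2,e_3$ gives $\Psi_1=(e_1\wedge(e_2+e_3))\otimes\theta$, with $\theta$ skew.

Apply (5.8) with $\zeta=z_1$ and $\eta$ in $J_2$ or $J_3$. It shows that $\theta u$ is orthogonal to $\sigma_2u$ and $\sigma_3u$. It is also orthogonal to $u$. Hence $\theta=c_1\sigma_1$ for a constant $c_1$. The same argument gives constants $c_2,c_3$ for $\Psi_2,\Psi_3$.

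For $\zeta=\sum e_i\otimes u_i+\sum t_iz_i\in E$, we then have
$$\varphi=-2\sqrt3\sum c_it_i\sigma_iu_i.$$
So (5.9) determines every product $c_ic_l$. Thus $\psi$ is unique up to sign, and the isometry $m\mapsto-m$ removes the sign. There is therefore at most one cubic of type $(4,5)$. Row 5 has this type [T1, §6.4].

This completes the proof of the theorem. ∎
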